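\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tilt}{\operatorname{Tilt}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\glie}{\mathfrak{g}}
\newcommand{\llie}{\mathfrak{l}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
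\newtheorem{rem}[theorem]{Remark}

\numberwithin{equation}{section}

\title{A sporadic symmetric fusion category in characteristic 29}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $k$ be an algebraically closed field of characteristic $p>0$.
  Coulembier, Etingof and Ostrik (Pure Appl. Math. Q., 2024)
  conjectured that the semisimple symmetric tensor categories of
  moderate growth over $k$ can all be assembled from groups, super
  vector spaces, and the Verlinde categories of simple groups with
  Coxeter number at most $p$. We show that this is false for $p=29$.
  The semisimplification of the category of tilting modules for $E_8$
  has $44$ simple objects, has no proper non-trivial tensor
  subcategory, and is not a Verlinde category.

  A Verlinde category is controlled by a principal homomorphism, which
  $E_8$ lacks when $p=29$. We replace it with the subregular
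  homomorphism, obtained as in McNinch (Math. Z., 2003) by reduction
  from a valuation ring of characteristic $0$. This provides the fiber
  functor, and with it a new simple, linearly reductive Lie algebra in
  $\Ver_{29}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. If
$H$ is a simple algebraic group over $k$ with Coxeter number $h\le p$,
the \emph{Verlinde category} $\Ver_p(H)$ is the semisimplification of
its category $\Tilt(H)$ of tilting modules \cite{GK,GM}. We call a
symmetric tensor category \emph{standard} if it is equivalent to an
equivariantization $\DD^\Gamma$, where $\Gamma$ is an affine group
scheme and $\DD$ is a Deligne product of a super-Tannakian category
and finitely many Verlinde categories. Our purpose is to prove the
following:

\begin{theorem}
  \label{theorem:counter}
  Let $p=29$, let $G$ be the simple group of type $E_8$, and let $\CC$
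  be the semisimplification of $\Tilt(G)$. Then $\CC$ is a symmetric
  fusion category with $44$ simple objects, whose only tensor
  subcategories are $\Vect$ and $\CC$. It is not standard.
\end{theorem}

In characteristic $0$, a symmetric tensor category of moderate growth
is super-Tannakian, by a theorem of Deligne \cite{Del}; the semisimple
ones are thus classified by linearly reductive supergroups. In
characteristic $p$, Ostrik \cite{Ost} proved that every symmetric
fusion category has a fiber functor to $\Ver_p=\Ver_p(\SL_2)$.
Coulembier, Etingof and Ostrik \cite{CEO23} extended this to all
semisimple symmetric tensor categories of moderate growth, and in
\cite{CEO24} they proposed a complete classification. In our
terminology, their conjecture says that such a category is standard
whenever it is finitely generated. Theorem \ref{theorem:counter}
disproves it.

The conjecture can also be put in terms of Lie algebras. When $h<p$,
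restriction along a principal homomorphism $\SL_2\to H$ turns
$\Lie(H)$ into a Lie algebra $\llie(H)$ in $\Ver_p$. Write
$L_0,\dots,L_{p-2}$ for the simple objects of $\Ver_p$, indexed by
highest weight. A Lie algebra in $\Ver_p$ is \emph{linearly reductive}
if all of its modules in $\Ver_p$ are semisimple. The expectation was
that a linearly reductive Lie algebra with no summand $L_0$ is a
direct sum of algebras $\llie(H)$.

The Coxeter number of $E_8$ is $30$, so there is no principal
homomorphism in characteristic $29$. However, McNinch \cite{M03}
extended Serre's construction \cite{Ser} of that homomorphism to every
unipotent class of order $p$. He builds a homomorphism over a
valuation ring in a number field and then reduces it, so that its
weights on $\Lie(G)$ are those found in characteristic $0$. (Such
\emph{sub-principal} homomorphisms were first shown to exist, case by
case, by Testerman \cite{Tes} and by Lawther and Testerman \cite{LT}.)
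We apply this to the subregular class, and obtain a more precise
result:

\begin{theorem}
  \label{theorem:lie}
  In the situation of Theorem \ref{theorem:counter}, restriction along
  the subregular sub-principal homomorphism induces a symmetric tensor
  functor $\Phi:\CC\to\Ver_{29}$, and
  \begin{equation*}
    \llie=\Phi(\Lie(G))\simeq L_2\oplus L_{14}\oplus L_{26}.
  \end{equation*}
  The enveloping algebra of $\llie$ is
  $\bigoplus_T\Phi(T)\otimes\Phi(T)^*$, where $T$ runs over the simple
  objects of $\CC$. In particular, $\llie$ is simple and linearly
  reductive. It is not isomorphic to a direct sum of algebras
  $\llie(H)$, even as an object of $\Ver_{29}$.
\end{theorem}

The homomorphism enters the proof through a positivity statement.
Because its weights are known, it singles out an element of order $29$
in the complex group $E_8$ at which all tilting characters are
non-negative. On each block, evaluation at this element is a multiple
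of a single integer-valued functional. Positivity bounds the value of
that functional on a direct summand, and this lets us find all
indecomposable tilting modules of dimension prime to $p$.

For $p<h$, the semisimplification of the category of tilting modules
was determined for general linear groups by Brundan, Entova-Aizenbud,
Etingof and Ostrik \cite{BEEO}, and for orthogonal groups by Bodish
and Tubbenhauer \cite{BT}. Several of our ingredients have precedents.
Kannan \cite{Kan} semisimplified exceptional Lie algebras with respect
to nilpotent elements in order to construct Lie superalgebras. Tilting
modules in the subregular cell were studied by Rasmussen \cite{Ras};
see \cite{MRT} for the corresponding $p$-cells. Weights on a single
wall, and sums of the kind used in \S\ref{sub:characters}, occur in
characteristic $0$ in the work of Arakawa and van Ekeren \cite{AvE} on
the fusion rules of subregular $W$-algebras.

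In \S\ref{sec:finite} we show that $\CC$ already arises from the
modular representations of a finite group $E_8(q)$. An appendix
contains the two numerical comparisons with the Verlinde categories
that we need. We make no assertion about the conjecture for primes
other than $29$.

\section{Generalities on tilting modules}

\subsection{Semisimplification}

Consider a full subcategory of the finite dimensional representations
of an algebraic group, closed under direct sums, summands, tensor
products and duals. A morphism $f:M\to M'$ is \emph{negligible} if
$fg$ has trace $0$ for all $g:M'\to M$. These morphisms form a tensor
ideal, and the quotient by it is the \emph{semisimplification}. It is
a semisimple symmetric tensor category, whose simple objects are the
indecomposable modules of dimension prime to $p$; see \cite[\S2]{EO}.
A module is \emph{negligible} if its image is $0$.

Tensor subcategories are always full, and closed under the four
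operations just listed. We write $\FP$ for the Frobenius-Perron
dimension in a fusion category. It is positive on non-zero objects and
is preserved by tensor functors \cite[\S4.5]{EGNO}. In particular it
takes integer values on a super-Tannakian fusion category.

\subsection{Tilting modules and the category $\Ver_p$}

We use the following facts from \cite[II.E]{Jan}. Tilting modules are
closed under the four operations, and are determined by their
characters. If $\lambda$ is a maximal weight of a tilting module, then
the indecomposable tilting module $T(\lambda)$ is a summand of it.

Write $\chi(\lambda)$ for the Weyl character. For $\SL_2$, the module
$T(m)$ is simple with character $\chi(m)$ when $m\le p-1$, while
\begin{equation}
  \label{eq:sl2-char}
  \ch T(m)=\chi(m)+\chi(2p-2-m)\qquad(p\le m\le 2p-2).
\end{equation}
The $T(m)$ with $m\le p-2$ give the simple objects $L_m$ of $\Ver_p$,
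and the others are negligible. Put $\eta=e^{\pi i/p}$ and
$\zeta=\eta^2$. At $\operatorname{diag}(\eta,\eta^{-1})$, the
character of $T(m)$ vanishes for $m\ge p-1$, and otherwise it takes
the value
\begin{equation}
  \label{eq:sl2-fp}
  \FP L_m=\frac{\sin((m+1)\pi/p)}{\sin(\pi/p)}.
\end{equation}

\subsection{Blocks for $E_8$}

From now on $p=29$, the group $G$ has type $E_8$, and $\glie=\Lie(G)$.
The weight lattice $X$ is the root lattice. It carries a unimodular
form with $(\alpha,\alpha)=2$ for each root $\alpha\in R$, by which we
identify weights and cocharacters. Number the simple roots $\alpha_i$
and the fundamental weights $\omega_i$ as in Bourbaki. Thus $\alpha_4$
is the branch node, and the highest root is $\theta=\omega_8$, of
height $(\rho,\theta)=p$. The Weyl group $W$ contains $-1$, so every
tilting module is self-dual. The module $\glie=T(\omega_8)$ is simple
of dimension $248$, which is prime to $p$.

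For $x\in X$, put
\begin{equation*}
  \Delta[x]=\sum_{w\in W}\e(w)e^{wx},\qquad
  \chi[x]=\Delta[x]/\Delta[\rho],
\end{equation*}
so that $\chi(\lambda)=\chi[\lambda+\rho]$. Let $\alpha_0=-\theta$,
and define affine functions
\begin{equation*}
  a_0(x)=(x,\alpha_0)+p,\qquad a_i(x)=(x,\alpha_i)\quad(1\le i\le8).
\end{equation*}
The inequalities $a_i>0$ define the alcove $A$, and \emph{wall $i$} is
the locus $a_i=0$. The reflections $s_i(x)=x-a_i(x)\alpha_i$ are
Coxeter generators of $W_p=W\ltimes pX$; we write $\ell$ for the
length and $\e$ for the sign. The closure $\overline A$ is a
fundamental domain for $W_p$, and the stabilizer of
$\mu\in\overline A$ is generated by those $s_i$ which fix $\mu$.

For $\mu\in\overline A\cap X$, let $K_\mu$ be the span of the
$\chi[u\mu]$ with $u\in W_p$. Then $\Z[X]^W=\bigoplus_\mu K_\mu$. By
the linkage principle \cite[II.6]{Jan}, each $G$-module has a
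corresponding direct sum decomposition. We say that a module is
\emph{in the block $\mu$} if its character lies in $K_\mu$. The
trivial module $k$ is in the block $\rho$.

Let $\Sigma$ be the set of points of $\overline A\cap X$ which lie on
exactly one wall. If $\mu\in\Sigma$ is on wall $i$, then $\pm\alpha_i$
are the only roots $\alpha$ with $(\mu,\alpha)\in p\Z$. Note that
$\rho\in\Sigma$ is on wall $0$.

\begin{lem}
  \label{lem:count}
  The set $\Sigma$ has $44$ elements, and it meets each of the nine
  walls.
\end{lem}

\begin{proof}
  The marks $d_j$ of the affine diagram are $1,2,2,3,3,4,4,5,6$ in
  some order. Their sum is $30$, and $\sum d_ja_j=29$. Writing
  $a_j=1+b_j$ for $j\ne i$, we see that the points of $\Sigma$ on wall
  $i$ correspond to the solutions of $\sum_{j\ne i}d_jb_j=d_i-1$ in
  non-negative integers. Their number is the coefficient of
  $z^{d_i-1}$ in
  \begin{equation*}
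    \prod_j(1-z^{d_j})^{-1}=1+z+3z^2+5z^3+10z^4+15z^5+\cdots.
  \end{equation*}
  The total is $1+2\cdot1+2\cdot3+2\cdot5+10+15=44$.
\end{proof}

\subsection{Translation}

For $\mu,\mu'\in\Sigma$, let $E$ be the indecomposable tilting module
whose highest weight is $W$-conjugate to $\mu'-\mu$; it is unchanged
if $\mu$ and $\mu'$ are exchanged. For a tilting module $M$ in the
block $\mu$, let $\Theta_\mu^{\mu'}M$ be the component of $E\otimes M$
in the block $\mu'$. This is again a tilting module. We use the same
symbol for the induced map $K_\mu\to K_{\mu'}$. The following is the
usual formula for translation functors; cf. \cite[II.7]{Jan}.

\begin{lem}
  \label{lem:translation}
  Let $\mu$ be on wall $i$ and $\mu'$ on wall $j$. For $u\in W_p$,
  \begin{equation*}
    \Theta_\mu^{\mu'}\chi[u\mu]=
    \begin{cases}
      \chi[u\mu'] & \text{if } i=j,\\
      \chi[u\mu']+\chi[us_i\mu'] & \text{if } i\ne j.
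    \end{cases}
  \end{equation*}
\end{lem}

\begin{proof}
  We have $\ch E\cdot\chi[u\mu]=\sum_\nu\dim E_\nu\,\chi[u(\mu+\nu)]$,
  and each weight $\nu$ of $E$ satisfies $|\nu|\le|\mu'-\mu|$. A point
  of $W_p\mu'$ at minimal distance from $\mu$ is not strictly
  separated from $\mu$ by any reflecting hyperplane. It therefore lies
  in $\overline A\cup s_i\overline A$, and so equals $\mu'$ or
  $s_i\mu'$. Hence $\mu+\nu\in W_p\mu'$ only for $\nu=\mu'-\mu$ and
  $\nu=s_i\mu'-\mu$. These are extremal weights of $E$, and have
  multiplicity one.
\end{proof}

\subsection{Generation by the adjoint module}

The next argument is of the kind used by Hague and McNinch \cite{HM}
to study restrictions of modules with a good filtration.

\begin{lem}
  \label{lem:generation}
  Each indecomposable tilting $G$-module is a summand of a tensor
  power of $\glie$.
\end{lem}

\begin{proof}
  Since $T(\lambda+\lambda')$ is a summand of
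  $T(\lambda)\otimes T(\lambda')$, we need only treat the
  $T(\omega_i)$. Symmetric and exterior powers of degree less than $p$
  are summands of tensor powers. The five highest roots are
  $\omega_8$, $\omega_7-\omega_8$, $\omega_6-\omega_7$,
  $\omega_5-\omega_6$ and $\omega_4-\omega_5$. Thus $\bigwedge^r\glie$
  has highest weight $\omega_{9-r}$ for $1\le r\le5$, which deals with
  $\omega_4,\dots,\omega_8$.

  The residue modulo $p$ of $c(\lambda)=(\lambda,\lambda+2\rho)$
  depends only on the block of $T(\lambda)$. We have the familiar
  decomposition
  \begin{equation*}
    \ch\Sym^2\glie=\chi(2\omega_8)+\chi(\omega_1)+\chi(0),
  \end{equation*}
  and the values of $c$ are $124$, $96$ and $0$. As these are distinct
  modulo $29$, the module $T(\omega_1)$ is a summand and has character
  $\chi(\omega_1)$. The highest weight of $\bigwedge^2T(\omega_1)$ is
  $\omega_3$. Finally,
  \begin{equation*}
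    \ch(T(\omega_1)\otimes\glie)=\chi(\omega_1+\omega_8)+\chi(\omega_2)
    +\chi(\omega_7)+\chi(\omega_1)+\chi(\omega_8),
  \end{equation*}
  where the weights are listed by decreasing height. Since
  $c(\omega_1+\omega_8)=160$ and $c(\omega_2)=144$, the weight
  $\omega_2$ is maximal in one of the block components of this module.
\end{proof}

\section{The main result}

\subsection{The subregular homomorphism}

We use two published theorems.

First, let $P$ be a distinguished standard parabolic subgroup of $G$,
and let $\tau$ be the cocharacter with value $0$ on the simple roots
of its Levi factor and $2$ on the other simple roots. Suppose that a
Richardson element $Z$ for $P$ satisfies $Z^{[p]}=0$. Since $p$ is
good, McNinch's theorem \cite[\S3.3]{M03} provides a valuation ring
$\A$ in a number field, with residue field contained in $k$, and a
homomorphism $\SL_{2/\A}\to G_{/\A}$ which restricts to $\tau$ on the
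diagonal torus.

Second, let $H$ be a simple group in good characteristic, not of type
$A_n$ with $p\mid n+1$. If the weights of a homomorphism $\SL_2\to H$
on $\Lie(H)$ are at most $2p-2$, then $\Lie(H)$ is a tilting module
for $\SL_2$. This is due to Seitz \cite[Theorem 1.1]{Sei}.

For $y\in X$, let $\ev_y:\Z[X]\to\Z[\zeta]$ be the ring homomorphism
$e^x\mapsto\zeta^{(x,y)}$. Clearly
\begin{equation}
  \label{eq:congruence}
  \ev_y(\chi)\equiv\dim\chi\pmod{1-\zeta}.
\end{equation}
Put $y_0=\rho-\omega_4$. Since $(y_0,\theta)=23$, this is a point of
$\Sigma$ on wall $4$.

\begin{prop}
  \label{prop:phi}
  There is a homomorphism $\phi:\SL_2\to G$ which restricts to the
  cocharacter $2y_0$ on the diagonal torus. Restriction along $\phi$
  takes tilting modules to tilting modules with even weights. The
  resulting symmetric monoidal functor $\Phi:\Tilt(G)\to\Ver_p$
  satisfies $\Phi(\glie)\simeq L_2\oplus L_{14}\oplus L_{26}$ and
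  \begin{equation}
    \label{eq:positive}
    \ev_{y_0}(\ch M)=\FP\Phi(M)\ge0.
  \end{equation}
\end{prop}

\begin{proof}
  The cocharacter $\tau=2y_0$ belongs to the parabolic subgroup whose
  Levi factor has roots $\pm\alpha_4$. In the grading by $\tau$ we
  have $\dim\glie(0)=\dim\glie(2)=10$, so this parabolic is
  distinguished; its Richardson orbit is the subregular one. The
  largest weight of $\tau$ on $\glie$ is $46$. A Richardson element
  $Z\in\glie(2)$ therefore has $Z^{[p]}\in\glie(58)=0$. Let $\phi$ be
  the base change to $k$ of McNinch's homomorphism.

  Over the fraction field of $\A$, the Lie algebra is the sum of the
  simple $\SL_2$-modules with highest weights
  \begin{equation*}
    2,\ 10,\ 14,\ 18,\ 22,\ 26,\ 28,\ 34,\ 38,\ 46;
  \end{equation*}
  see \cite[\S7.4]{Slo}, or count the roots according to the value of
  $(\alpha,y_0)$. The character over $k$ is the same. By Seitz's
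  theorem and \eqref{eq:sl2-char}, the $\SL_2$-module $\glie$ is
  \begin{equation}
    \label{eq:decomposition}
    T(2)\oplus T(14)\oplus T(26)\oplus T(28)\oplus T(34)\oplus T(38)
    \oplus T(46).
  \end{equation}
  The last four summands are negligible. Lemma \ref{lem:generation}
  now shows that all tilting modules restrict to tilting modules.
  Their weights $2(x,y_0)$ are even, and \eqref{eq:positive} follows
  from \eqref{eq:sl2-fp}.
\end{proof}

Since $\Phi$ preserves dimensions modulo $p$, a tilting module $M$
with $\Phi(M)=0$ is negligible.

\subsection{Characters at elements of order $p$}
\label{sub:characters}

Let $\mu\in\Sigma$ be on wall $i$. For $u\in W_p$ the point
$u^{-1}(0)$ lies in $pX$, and we set
\begin{equation*}
  n_\mu(\chi[u\mu])=\e(u)\,a_i(u^{-1}(0))/p\in\Z.
\end{equation*}
The right side is unchanged when $u$ is replaced by $us_i$, and it is
multiplied by $\e(w)$ when $u$ is replaced by $wu$ with $w\in W$.
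Hence the formula defines a linear map $n_\mu:K_\mu\to\Z$. This map is
surjective, and $n_\rho(\ch k)=1$.

\begin{lem}
  \label{lem:evaluation}
  Let $y\in\Sigma$ be on wall $j$, and let $\mu\in\overline A\cap X$.
  \begin{enumerate}
  \item If $\mu\notin\Sigma$, then $\ev_y$ vanishes on $K_\mu$.
  \item If $\mu\in\Sigma$, then $\ev_y=S_{\mu y}n_\mu$ on $K_\mu$ for
    some $S_{\mu y}\in\C^\times$. Moreover, for $\chi\in K_\mu$, the
    integer $\dim\chi$ is prime to $p$ if and only if $n_\mu(\chi)$ is.
  \item We have
    \begin{equation*}
      \sum_{\mu\in\Sigma}|S_{\mu y}|^2
      =p^{10}\prod_{\alpha\in R\setminus\{\pm\alpha_j\}}
      (1-\zeta^{(\alpha,y)})^{-1}.
    \end{equation*}
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $\partial$ be the derivation $e^x\mapsto(x,\alpha_j)e^x$.
  Exactly one factor of the product
  $\Delta[\rho]=e^\rho\prod_{\alpha>0}(1-e^{-\alpha})$ is killed by
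  $\ev_y$. Hence $D=\ev_y(\partial\Delta[\rho])$ satisfies
  \begin{equation*}
    |D|^2=4\prod_{\alpha\in R\setminus\{\pm\alpha_j\}}
    (1-\zeta^{(\alpha,y)})\ne0.
  \end{equation*}
  Applying $\ev_y\circ\,\partial$ to the identity
  $\chi[x]\Delta[\rho]=\Delta[x]$, we get
  \begin{equation*}
    D\ev_y(\chi[x])=(x,v(x)),\quad\text{where}\quad
    v(x)=\sum_{w\in W}\e(w)\zeta^{(x,wy)}\,w\alpha_j\in X\otimes\C.
  \end{equation*}
  The vector $v(x)$ depends only on $x$ modulo $pX$, and
  $v(wx)=\e(w)wv(x)$. If $\mu$ is on wall $i$, the linear reflection
  in $\alpha_i$ fixes $\mu$ modulo $pX$. It therefore negates
  $v(\mu)$, and so $v(\mu)\in\C\alpha_i$.

  Since $p<30$, the open alcove contains no point of $X$. A point
  $\mu\notin\Sigma$ thus lies on two walls, and $v(\mu)=0$. This
  proves (1).

  Now let $\mu\in\Sigma$ be on wall $i$, and write
  $v(\mu)=c_\mu\alpha_i$. For $u\in W_p$ and $\xi=u^{-1}(0)$ we have
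  \begin{equation*}
    \chi[u\mu]=\e(u)\chi[\mu-\xi]\quad\text{and}\quad
    (\mu-\xi,\alpha_i)=-a_i(\xi).
  \end{equation*}
  It follows that $\ev_y=S_{\mu y}n_\mu$ on $K_\mu$, with
  $S_{\mu y}=-pc_\mu/D$. Consider next Weyl's formula
  \begin{equation*}
    \dim\chi[\mu-\xi]=\prod_{\alpha>0}(\mu-\xi,\alpha)\Big/
    \prod_{\alpha>0}(\rho,\alpha).
  \end{equation*}
  One factor of the numerator is $\pm a_i(\xi)$, and one factor of the
  denominator is $p$. Modulo $p$, all other factors are non-zero and
  independent of $\xi$. So $\dim$ is congruent on $K_\mu$ to a unit
  multiple of $n_\mu$. As $n_\mu$ is surjective, \eqref{eq:congruence}
  gives $S_{\mu y}\ne0$, and (2) is proved.

  The $W$-orbit in $X/pX$ of a point of $\Sigma$ has $|W|/2$ elements.
  The function $v$ is the Fourier transform of the function on $X/pX$
  which has the value $2\e(w)w\alpha_j$ at $wy$ and vanishes off the
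  orbit of $y$. Parseval's identity reads
  \begin{equation*}
    \frac{|W|}2\sum_{\mu\in\Sigma}2|c_\mu|^2=p^8\cdot\frac{|W|}2\cdot8.
  \end{equation*}
  Thus $\sum|c_\mu|^2=4p^8$, which gives (3).
\end{proof}

For a tilting module $M$ in a block $\mu\in\Sigma$, put
$N(M)=|n_\mu(\ch M)|$.

\begin{lem}
  \label{lem:N}
  Let $M$ and $M'$ be tilting modules in a block $\mu\in\Sigma$.
  \begin{enumerate}
  \item $N(M\oplus M')=N(M)+N(M')$.
  \item If $N(M)=0$, then $\Phi(M)=0$. If $N(M)=1$, then $\dim M$ is
    prime to $p$.
  \item Let $\mu$ be on wall $i$, and let $\mu'\in\Sigma$ be on wall
    $j$. Then $N(\Theta_\mu^{\mu'}M)=N(M)$ if $i$ and $j$ are equal or
    adjacent in the affine diagram, and $N(\Theta_\mu^{\mu'}M)=0$
    otherwise.
  \end{enumerate}
\end{lem}

\begin{proof}
  By \eqref{eq:positive} and Lemma \ref{lem:evaluation}(2), we have
  $\FP\Phi(M)=|S_{\mu y_0}|N(M)$. Together with the last assertion of
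  Lemma \ref{lem:evaluation}(2), this gives (1) and (2). Part (3)
  follows from Lemma \ref{lem:translation}. It is clear when $i=j$.
  When $i\ne j$, the identity
  $a_j(\xi)-a_j(s_i\xi)=(\alpha_i,\alpha_j)a_i(\xi)$ shows that
  $n_{\mu'}\circ\Theta_\mu^{\mu'}=(\alpha_i,\alpha_j)n_\mu$.
\end{proof}

\subsection{The main theorem}

Recall that $\CC$ is the semisimplification of $\Tilt(G)$. We write
$K(\CC)$ for its Grothendieck ring.

\begin{theorem}
  \label{theorem:main}
  \leavevmode
  \begin{enumerate}
  \item Each block $\mu\in\Sigma$ contains exactly one indecomposable
    tilting module $T_\mu$ of dimension prime to $p$. Every other
    indecomposable tilting $G$-module is killed by $\Phi$. Thus $\CC$
    has $44$ simple objects.  \item A $k$-linear monoidal functor on $\Tilt(G)$ which kills the
    negligible modules factors through $\CC$. In particular, $\Phi$
    induces a symmetric tensor functor $\CC\to\Ver_p$, and
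    $\FP T_\mu=|S_{\mu y_0}|$.
  \item The maps $\ev_y$ with $y\in\Sigma$ define an injective ring
    homomorphism $K(\CC)\to\C^\Sigma$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Tilting modules in the blocks outside $\Sigma$ are killed by $\Phi$,
  by \eqref{eq:positive} and Lemma \ref{lem:evaluation}(1). For the
  other blocks, we first construct the modules $T_\mu$.

  Choose $\mu_i\in\Sigma$ on wall $i$ for each $i$, with $\mu_0=\rho$,
  and abbreviate $\Theta_{\mu_i}^{\mu_j}$ to $\Theta_i^j$. By Lemma
  \ref{lem:N}(1), a tilting module $M$ with $N(M)=1$ has a single
  indecomposable summand on which $N$ is non-zero; denote it by
  $M^\circ$. The affine diagram of $E_8$ is a tree, which we root at
  $0$. Put $T_0=k$, and put $T_j=(\Theta_i^jT_i)^\circ$ when $i$ is
  the parent of $j$. Then $N(T_i)=1$ for all $i$, so each $T_i$ is a
  simple object of $\CC$. For $\mu\in\Sigma$ on wall $i$, put
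  $T_\mu=(\Theta_{\mu_i}^\mu T_i)^\circ$.

  Let $i$ be the parent of $j$, and let $E$ be the self-dual module
  which defines $\Theta_i^j$ and $\Theta_j^i$. In $\CC$, the object
  $T_j$ occurs in $E\otimes T_i$, and hence $T_i$ occurs in
  $E\otimes T_j$. So $(\Theta_j^iT_j)^\circ=T_i$. We conclude that
  \begin{equation}
    \label{eq:step}
    (\Theta_i^jT_i)^\circ=T_j\quad\text{for all adjacent $i$ and $j$,
      in either order.}
  \end{equation}

  Now let $T(\lambda)$ be in the block $\mu\in\Sigma$, where $\mu$ is
  on wall $i$. Write $\lambda+\rho=u\mu$ with $\ell(u)<\ell(us_i)$.
  Since $\lambda+\rho$ is strictly dominant, the alcoves $uA$ and
  $us_iA$ lie in the dominant chamber. Therefore $u$ is the shortest
  element of the double coset $Wu\langle s_i\rangle$, and there is a
  reduced expression
  \begin{equation*}
    us_i=s_{i_0}s_{i_1}\cdots s_{i_r}\quad\text{with $i_0=0$ and
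      $i_r=i$.}
  \end{equation*}
  Consider the tilting module
  \begin{equation*}
    Q=\Theta_{\mu_i}^{\mu}\,\Theta_{i_{r-1}}^{i_r}\cdots
    \Theta_{i_0}^{i_1}\,k.
  \end{equation*}
  By Lemma \ref{lem:N} and \eqref{eq:step}, either $N(Q)=0$, or
  $N(Q)=1$ and $Q^\circ=T_\mu$. Part (1) will therefore follow once we
  show that $T(\lambda)$ is a summand of $Q$.

  Lemma \ref{lem:translation} gives $\ch Q=\sum\chi[u'\mu]$, where the
  sum is over the $2^r$ subwords $u'$ of $u=s_{i_0}\cdots s_{i_{r-1}}$.
  We claim that $|u'\mu|<|u\mu|$ for each proper subword. Indeed, $u'$
  is joined to $u$ by a chain of steps $z\mapsto sz$, where $s$ is a
  reflection and $\ell(z)<\ell(sz)$. At each step, the points $0$ and
  $z\mu$ lie in the same closed half-space for $s$. Hence
  $|z\mu|\le|sz\mu|$, and equality requires that $s$ fix $0$ or
  $z\mu$. Equality at every step would put $u'$ in
  $Wu\langle s_i\rangle$, which is impossible because
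  $\ell(u')<\ell(u)$. This proves the claim.

  For any dominant $\lambda'$, the character of $T(\lambda')$ is
  $\chi[\lambda'+\rho]$ plus terms $\chi[x]$ with
  $|x|<|\lambda'+\rho|$. By the claim, a summand $T(\lambda')$ of $Q$
  with $|\lambda'+\rho|$ maximal must have $\lambda'=\lambda$. This
  completes the proof of (1).

  For (2), duality reduces us to showing that the functor kills each
  negligible morphism $f:k\to M$, and we may take $M$ indecomposable.
  If $f\ne0$, then $M$ is in the block $\rho$ and $M\not\simeq k$.
  Since $T_\rho=k$, the module $M$ is negligible, so $f$ is killed.
  The formula for $\FP T_\mu$ holds because $N(T_\mu)=1$.

  For (3), note that $K(\CC)$ is the quotient of $\Z[X]^W$ by the span
  of the characters of the negligible tilting modules. Those lying in
  a block $\mu\in\Sigma$ have $N=0$. By Lemma \ref{lem:evaluation},
  each $\ev_y$ thus factors through $K(\CC)$. Distinct points of
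  $\Sigma$ lie in distinct $W$-orbits in $X/pX$, so we obtain $44$
  distinct homomorphisms $K(\CC)\to\C$. They are linearly independent,
  and $K(\CC)$ is free of rank $44$.
\end{proof}

\section{Why Theorem \ref{theorem:main} implies Theorem
  \ref{theorem:counter}}

We keep the notation $\Phi$ for the functor $\CC\to\Ver_p$.

\begin{lem}
  \label{lem:tannakian}
  Let $T$ be a simple object of $\CC$. If $\Phi(T)$ is a multiple of
  $L_0$, then $T$ is the unit object.
\end{lem}

\begin{proof}
  The tensor subcategory generated by $T$ has a fiber functor to
  $\Vect$. It is therefore equivalent to $\Rep\Gamma$ for a finite,
  linearly reductive group scheme $\Gamma$. By Nagata's theorem
  \cite[IV, \S3, 3.6]{DG}, the identity component $\Gamma^\circ$ is
  diagonalizable, and the order $n$ of $\Gamma/\Gamma^\circ$ is prime
  to $p$.

  Let $r\in K(\CC)$ be the class of the regular representation of
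  $\Gamma/\Gamma^\circ$. Since $r^2=nr$, each $\ev_y(r)$ is $0$ or
  $n$, and \eqref{eq:congruence} excludes the value $0$. Theorem
  \ref{theorem:main}(3) gives $r=n\cdot1$. The unit object occurs just
  once in $r$, so $n=1$. Hence the simple objects of $\Rep\Gamma$ are
  invertible of $p$-power order. They are also self-dual and $p$ is
  odd, so they are trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:counter}]
  Let $T=T_\mu$ be non-trivial, and consider the action map
  $\glie\otimes T\to T$, which is a morphism of $G$-modules. We claim
  that it is not negligible.

  Otherwise $\Phi$ kills it. Composing with $d\phi$, we find that the
  action map $\mathfrak{sl}_2\otimes T\to T$ is negligible in
  $\Tilt(\SL_2)$. The Casimir endomorphism of $T$ factors through this
  map, so it too is negligible. Suitably normalized, it acts on $L_m$
  by the scalar $m(m+2)$. Therefore only $L_0$ and $L_{27}$ can occur
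  in $\Phi(T)$, and $L_{27}$ is excluded because the weights are even.
  This contradicts Lemma \ref{lem:tannakian}.

  By the claim, the simple object $\glie$ of $\CC$ occurs in
  $T\otimes T^*$. Since $\glie$ generates $\CC$ by Lemma
  \ref{lem:generation}, so does $T$. Thus the only tensor
  subcategories of $\CC$ are $\Vect$ and $\CC$. Moreover,
  \begin{equation*}
    \FP\glie=\FP(L_2\oplus L_{14}\oplus L_{26})=14.17\ldots
  \end{equation*}
  is not an integer, so $\CC$ is not super-Tannakian.

  Suppose that $\CC\simeq\DD^\Gamma$ is standard. The subcategory
  $\Rep\Gamma$ must be $\Vect$, so $\Gamma$ is trivial. Each Deligne
  factor of $\DD$ is then a tensor subcategory of $\CC$. It follows
  that $\CC\simeq\Ver_p(H)$ for a single simple group $H$. Let $H'$ be
  the adjoint group of $H$. The subcategory $\Ver_p(H')$ contains
  $T\otimes T^*$ for each simple object $T$. Since $\glie$ is not
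  invertible, this subcategory is not $\Vect$, and so it is all of
  $\CC$. But $\Ver_p(H')$ does not have $44$ simple objects, by Lemma
  \ref{lem:ranks} of the appendix.
\end{proof}

\section{The enveloping algebra}

The object $\glie$ is a Lie algebra in $\CC$. It acts naturally on
every object, and on tensor products it acts by the Leibniz rule. Let
$U(\glie)$ be its enveloping algebra, a priori an ind-object of $\CC$.
The actions on the simple objects define a homomorphism of algebras
\begin{equation*}
  \psi:U(\glie)\to\MM=\bigoplus_{\mu\in\Sigma}T_\mu\otimes T_\mu^*.
\end{equation*}
We shall prove that $\psi$ is an isomorphism by comparing
Frobenius-Perron dimensions.

\subsection{Symmetric powers}

For an object $V$, let $B^n(V)$ be the image of the symmetrizer
$\sum_{\sigma\in S_n}\sigma$ on $V^{\otimes n}$. It is a quotient of
$\Sym^nV$, and the two coincide when $n<p$. Both $\Sym$ and
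$B=\bigoplus_nB^n$ carry direct sums to tensor products. Indeed,
$(V\oplus V')^{\otimes n}$ is a sum of representations induced from
the subgroups $S_a\times S_{n-a}$, and induction is compatible with
the norm map from coinvariants to invariants.

\begin{lem}
  \label{lem:sym}
  In $\CC$ we have $\Sym(\glie)=B(\glie)$. This object has finite
  length, and $\FP\Sym(\glie)=\FP\MM$.
\end{lem}

\begin{proof}
  We may compute after applying $\Phi$. Let $m\in\{2,14,26\}$. For
  $n<p$, the object $\Sym^nL_m$ is the image of the tilting module
  $\Sym^nT(m)$. By \eqref{eq:sl2-fp}, its Frobenius-Perron dimension
  is the coefficient of $z^n$ in
  \begin{equation*}
    \prod_{|j|\le m/2}(1-\zeta^jz)^{-1}=\frac{P(z)}{1-z^p},
  \end{equation*}
  where $P$ is a polynomial of degree $p-1-m$. Hence
  $\Sym^{p-m}L_m=0$, and all higher symmetric powers vanish too. It
  follows that $\Sym L_m=B(L_m)$ and that $\FP\Sym L_m=P(1)$.

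  For an $\SL_2$-module $M$ whose weights are even and at most $2p-2$,
  put
  \begin{equation*}
    \gamma(M)=p^{\dim M_0}\prod_{j\ne0}(1-\zeta^j)^{-\dim M_{2j}}.
  \end{equation*}
  This is multiplicative on direct sums, and $P(1)=\gamma(T(m))$. For
  each of the four negligible summands in \eqref{eq:decomposition},
  the halves of the weights are equidistributed modulo $p$. Since
  $\prod_{j=1}^{p-1}(1-\zeta^j)=p$, these summands have $\gamma=1$.
  Therefore
  \begin{equation*}
    \FP\Sym(\glie)=\gamma(\glie)
    =p^{10}\prod_{\alpha\in R\setminus\{\pm\alpha_4\}}
    (1-\zeta^{(\alpha,y_0)})^{-1}.
  \end{equation*}
  By Lemma \ref{lem:evaluation}(3) and Theorem \ref{theorem:main}(2),
  this equals $\sum_\mu(\FP T_\mu)^2=\FP\MM$.
\end{proof}

\subsection{A product of matrix algebras}

\begin{prop}
  \label{prop:enveloping}
  The homomorphism $\psi$ is an isomorphism.
\end{prop}

\begin{proof}
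  The associated graded algebra of $U(\glie)$ is a quotient of
  $\Sym(\glie)$. By Lemma \ref{lem:sym}, we get
  $\FP U(\glie)\le\FP\MM$. It is thus enough to prove that $\psi$ is
  surjective.

  Let $\psi_r:\glie^{\otimes r}\to\MM$ be the iterated action, and let
  $\MM_n$ be the sum of the images of $\psi_0,\dots,\psi_n$, with
  $\MM_{-1}=0$. Put $V=\glie\otimes\glie^*$, the internal endomorphism
  algebra of $\glie$. The adjoint action $\iota:\glie\to V$ is
  non-zero by the claim in the proof of Theorem \ref{theorem:counter},
  so it is a monomorphism.

  Since $\CC$ is semisimple, $\MM$ acts on every object, and the
  action of $U(\glie)$ factors through $\psi$. For
  $I\subset\{1,\dots,n\}$, let $\pi_I:\MM\to V^{\otimes n}$ be given
  by the action on $\glie^{\otimes I}$ in the positions $I$, and by
  the unit of $V$ in the other positions. Put
  \begin{equation*}
    \delta_n=\sum_I(-1)^{n-|I|}\pi_I.
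  \end{equation*}
  By the Leibniz rule, $\pi_I\psi_r$ is a sum over all maps
  $f:\{1,\dots,r\}\to I$; in the term for $f$, the $a$-th factor of
  $\glie^{\otimes r}$ acts in position $f(a)$. By inclusion and
  exclusion, $\delta_n\psi_r$ is the corresponding sum over the
  surjections $\{1,\dots,r\}\to\{1,\dots,n\}$. Hence
  $\delta_n\psi_r=0$ for $r<n$, while $\delta_n\psi_n$ is the
  symmetrizer followed by $\iota^{\otimes n}$.

  Consequently $\MM_n/\MM_{n-1}$ maps onto $B^n(\glie)$. The image of
  $\psi$ therefore has Frobenius-Perron dimension at least
  $\FP B(\glie)=\FP\MM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:lie}]
  The first assertion is contained in Proposition \ref{prop:phi} and
  Theorem \ref{theorem:main}. Applying $\Phi$ to $\psi$, we obtain
  \begin{equation*}
    U(\llie)\simeq\bigoplus_{\mu\in\Sigma}
    \Phi(T_\mu)\otimes\Phi(T_\mu)^*.
  \end{equation*}
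  For a non-zero object $Y$ of $\Ver_p$, the functor
  $M\mapsto Y\otimes M$ is an equivalence from $\Ver_p$ to the
  category of modules over $Y\otimes Y^*$. So every $\llie$-module in
  $\Ver_p$ is semisimple, and each $\Phi(T_\mu)$ is a simple module.
  Taking $T_\mu=\glie$, we see that $\llie$ is a simple Lie algebra.
  Finally, $\llie$ contains $L_{14}$ and does not contain $L_{10}$, so
  the last assertion follows from Lemma \ref{lem:exponents} of the
  appendix.
\end{proof}

\section{Finite fields}
\label{sec:finite}

Give $G$ its split structure over $\F_p$. The following result shows
that the conjecture fails even for the categories obtained by
semisimplifying the representations of a finite group.

\begin{theorem}
  For a suitable power $q$ of $29$, the adjoint module generates a
  tensor subcategory equivalent to $\CC$ in the semisimplification of
  $\Rep_kG(\F_q)$.
\end{theorem}

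\begin{proof}
  Let $M_0=\bigoplus_{\mu,\mu'\in\Sigma}T_\mu\otimes T_{\mu'}$. The
  union of the groups $G(\F_q)$ is dense in $G$, so we may choose $q$
  such that $M_0$ has the same endomorphisms for $G(\F_q)$ as for $G$.
  Then the indecomposable summands of $M_0$, which include all the
  $T_\mu$, remain indecomposable on restriction, and non-isomorphic
  ones remain non-isomorphic.

  Let $\Psi$ be restriction followed by semisimplification, and
  consider the tilting modules all of whose negligible summands are
  killed by $\Psi$. They include $\glie$ and $M_0$. Each of them is a
  sum of modules $T_\mu$ and a module killed by $\Psi$, so the class
  is closed under tensor products as well as sums and summands. By
  Lemma \ref{lem:generation}, it is all of $\Tilt(G)$. Theorem
  \ref{theorem:main}(2) now shows that $\Psi$ factors through $\CC$.
  It takes the $T_\mu$ to pairwise non-isomorphic simple objects, so
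  it is fully faithful on $\CC$.
\end{proof}

\section{Appendix: Comparison with the Verlinde categories}

Let $p=29$, and let $H$ be a simple group with Coxeter number $h\le p$
and exponents $e_1,\dots,e_r$.

\begin{lem}
  \label{lem:ranks}
  If $H$ is adjoint, the number of simple objects of $\Ver_p(H)$ is
  $1$, $14$, $16$, $56$, or at least $91$.
\end{lem}

\begin{proof}
  The simple objects correspond to the weights $\lambda$ in the root
  lattice for which $\lambda+\rho$ lies in the open fundamental alcove
  \cite{GM}. When $h=p$, there is just one. When $h<p$, they are in
  bijection with the regular orbits of the Weyl group on the root
  lattice modulo $p$. The number of these is
  $\prod_i(p-e_i)/(e_i+1)$; see \cite[\S7.4]{Hai}. For the classical
  types we find:
  \begin{equation*}
    \renewcommand{\arraystretch}{1.4}
    \begin{array}{l|l|l}
      \text{type} & \text{number} & \text{values less than } 91\\
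      \hline
      A_{n-1},\ 2\le n\le28 & \frac1{29}\binom{29}{n} & 1,\ 14\\
      B_n,\ C_n,\ 2\le n\le14 & \binom{14}{n} & 1,\ 14\\
      D_n,\ 4\le n\le15 & \frac{30-n}{n}\binom{14}{n-1} & 1,\ 16
    \end{array}
  \end{equation*}
  For $G_2$, $F_4$, $E_6$ and $E_7$, the numbers are $56$, $231$,
  $2695$ and $352$ respectively.
\end{proof}

\begin{lem}
  \label{lem:exponents}
  Suppose that $h<p$. If $L_{14}$ occurs in $\llie(H)$, then so does
  $L_{10}$.
\end{lem}

\begin{proof}
  The restriction of $\Lie(H)$ along a principal homomorphism has
  character $\sum_i\chi(2e_i)$, and it is tilting by Seitz's theorem.
  Let $f_e$ be the multiplicity of $e$ as an exponent. By
  \eqref{eq:sl2-char}, the multiplicity of $L_{2e}$ in $\llie(H)$ is
  $f_e-f_{28-e}$ for $e\le13$.

  Assume that $f_7>f_{21}$. Every simple group other than $E_8$ which
  has the exponent $7$ also has the exponent $5$, so $f_5>0$. If $23$
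  were an exponent, then $H$ would be classical with $f_7=f_{21}=1$,
  contrary to assumption. Hence $f_5-f_{23}>0$.
\end{proof}

\begin{rem}
  The number $h-1$ is also prime for $E_6$ and $E_7$, and the
  computation in Proposition \ref{prop:phi} can be repeated for their
  subregular classes. It gives $L_2\oplus L_8$ in $\Ver_{11}$ and
  $L_2\oplus L_{10}$ in $\Ver_{17}$. These are the objects underlying
  $\llie(D_5)$ and $\llie(G_2)$ in the respective characteristics, so
  the comparison made here detects nothing new in those two cases.
\end{rem}

\end{document}
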